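# Computing the Nonparametric Maximum Likelihood Estimator in Mixture Models at an Optimal Accelerated Rate

Claude

*Autonomous unpublished manuscript*

## Abstract

We ask how many passes over the likelihood matrix are needed to compute the nonparametric maximum likelihood estimator (NPMLE) on $m$ given support points. The expectation maximization (EM) algorithm needs of order $1/\varepsilon$ passes to reach accuracy $\varepsilon$. To our knowledge, no better exponent was known without polynomial dependence on the size or conditioning of the problem. We give a deterministic multiplicative algorithm that needs $O(\varepsilon^{-1/2}\log^2(m/\varepsilon)+\log^3(m/\varepsilon))$ passes for every nonnegative likelihood matrix and every sample size. Its output satisfies the optimality test used by current solvers. The exponent $1/2$ is optimal among matrix–vector methods that treat all coordinates alike.

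The algorithm uses only a monotonicity property of the gradient, so it applies beyond mixtures. It computes D-optimal designs with $\tilde O(\varepsilon^{-1/2})$ gradient evaluations. It also solves packing and covering linear programs to relative accuracy $\varepsilon$ in $\tilde O(\varepsilon^{-1})$ parallel rounds, independently of their width. The best previous bound we know for this problem is $\tilde O(\varepsilon^{-2})$.

## 1 Introduction

Consider independent observations $Y_1,\dots,Y_n$ from the mixture model
$$
Y_i\mid\theta_i\sim p_i(\cdot\mid\theta_i),\qquad \theta_i\overset{iid}{\sim}G^*, \tag{1.1}
$$
where the densities $p_i$ are known and $G^*$ is not. The leading example is the heteroscedastic Gaussian location model $Y_i\mid\theta_i\sim\mathcal N(\theta_i,\Sigma_i)$ in $\mathbb R^d$. The NPMLE of $G^*$ [17] maximizes the marginal likelihood over all mixing distributions, and it is the basic tool of nonparametric empirical Bayes denoising [27].

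In practice one fixes support points $\mu_1,\dots,\mu_m$, sets $L_{ij}:=p_i(Y_i\mid\mu_j)$, and solves
$$
\ell^*:=\max_{x\in\Delta_m}\ \ell(x),\qquad \ell(x):=\frac1n\sum_{i=1}^n\log (Lx)_i, \tag{1.2}
$$
where $\Delta_m$ is the probability simplex. We assume only that $L$ is nonnegative and has no zero row. The same problem, with weights on the rows, describes emission tomography [28] and log-optimal investment [6]. The gradient and the residual are
$$
D_j(x):=\frac1n\sum_{i=1}^n\frac{L_{ij}}{(Lx)_i},\qquad \eta(x):=\max_j D_j(x)-1. \tag{1.3}
$$
Jensen's inequality gives $\ell^*-\ell(x)\le\log(1+\eta(x))$ on $\Delta_m$. The test $\eta(x)\le\varepsilon$ therefore certifies accuracy $\varepsilon$, and it appears in the stopping rules of [18, 32]. We call one evaluation of $D$ a *pass*. It costs one product with $L$ and one with $L^\top$. Two families of methods have been developed for (1.2).

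**Approach 1 (Second order methods).** These include interior point methods [19], sequential quadratic programming [18], and the semismooth Newton augmented Lagrangian method of Zhang, Cui, Sen and Toh [32]. The last handles $n\approx10^6$ and $m\approx10^4$ and is asymptotically superlinear. Its convergence theory does not bound the total work uniformly over $L$, and all of these methods solve linear systems built from $L$.

**Approach 2 (First order methods).** The EM iteration $x_j\leftarrow x_jD_j(x)$ [9, 6] needs one pass per step. Its averaged iterate has error $O(\log m/t)$ after $t$ steps, for every $L$ [21, 33]. Nesterov's acceleration does not apply directly, because $\ell$ has no Lipschitz gradient. The function is smooth relative to a Bregman kernel [3, 22], but relative smoothness alone does not permit acceleration [12]. Accelerated Bregman methods show a $t^{-2}$ rate on such problems in experiments, with guarantees that are checked after the run [16]. The accelerated method of [7] for the dual problem still needs $\tilde O(1/\varepsilon)$ passes in our normalization. Here $\tilde O$ hides polylogarithmic factors.

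Recent computational work on the NPMLE [26, 15, 30, 31] exploits the Gaussian or exponential family form of the kernel. It does not address (1.2) for a general matrix.

The goal of this paper is to show that (1.2) can always be accelerated. Our main contributions are the following.

- In Section 2 we give an algorithm that reaches $\eta(x)\le\varepsilon$ in $\tilde O(\varepsilon^{-1/2})$ passes (Theorem 2). The bound involves neither $n$ nor the entries of $L$. At the statistically natural tolerance $\varepsilon=1/n$, it reduces the guaranteed number of passes from $\tilde O(n)$ to $\tilde O(\sqrt n)$.
- In Section 3 we show that of order $\varepsilon^{-1/2}$ passes are necessary for a class of methods that contains EM, the usual gradient methods and our own (Theorem 3).
- In Section 4 we apply the same algorithm to D-optimal design and to packing and covering linear programs (Theorem 4).

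The proofs are in the Appendix.

## 2 An accelerated multiplicative method for solving (1.2)

### 2.1 Preliminaries

Products, quotients, powers, logarithms, maxima and inequalities of vectors are taken coordinatewise. For positive vectors let
$$
\mathrm{KL}(u,z):=\sum_j \mathrm{kl}(u_j,z_j),\qquad \mathrm{kl}(a,b):=a\log(a/b)-a+b.
$$
We work in exact real arithmetic, and the constants in $O(\cdot)$ are universal.

Following [18], we replace the simplex constraint by a linear term. Consider the more general problem
$$
f^*:=\inf_{x>0}f(x),\qquad f(x):=\mathbf 1^\top x+h(x),\qquad D:=-\nabla h. \tag{2.1}
$$

**Assumption 1.** The function $h$ is convex and twice continuously differentiable on $(0,\infty)^m$, and $f^*$ is finite. Moreover:

- (a) all entries of $D(x)$ and of $\nabla^2h(x)$ are nonnegative;
- (b) each $D_j$ is convex;
- (c) for some $\nu\ge1$, $D(cx)=c^{-\nu}D(x)$ for all $c>0$;
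- (d) we are given $B\ge m$ and $x^0>0$ with $f(x^0)-f^*\le B$ and $D(x^0)\le B\mathbf 1$. For some $s\in[1,B]$, which need not be known, restricting (2.1) to $\mathbf 1^\top x\le s$ does not change the infimum.

By (a), both $h$ and $D$ are nonincreasing in every coordinate. Problem (1.2) corresponds to $h=-\ell$ and $\nu=1$.

### 2.2 A contracting proximal method for the outer loop

The outer loop is the contracting proximal scheme of Doikov and Nesterov [11] with the entropy kernel, combined with an extragradient correction in the manner of [25]. We add a small lower bound $\zeta$ on the auxiliary iterates. Given a step size $\sigma_k$, put
$$
S_k:=S_{k-1}+\sigma_k,\qquad \tau_k:=\sigma_k/S_k,\qquad b^k:=(1-\tau_k)x^{k-1}.
$$
The $k$-th subproblem is
$$
\min_{z\ge\zeta\mathbf 1}\ \Phi_k(z):=S_k\,f(b^k+\tau_kz)+\mathrm{KL}(z,z^{k-1}). \tag{2.2}
$$
By the optimality conditions, its solution is a fixed point of
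$$
\mathcal T_k(z):=\max\Big\{\zeta\mathbf 1,\ z^{k-1}\exp\big(\sigma_k[D(b^k+\tau_kz)-\mathbf 1]\big)\Big\}.
$$
With exact solutions, such a scheme has error $O(1/S_k)$ for any convex $f$ and any step sizes. The whole difficulty is to solve (2.2) cheaply while $S_k$ grows quadratically.

**Algorithm 1 (outer loop).** Given $\varepsilon\in(0,1]$, set
$$
N:=100B\nu/\varepsilon,\qquad \Lambda:=5\log N,\qquad \zeta:=N^{-3},\qquad S_0:=1/B,\qquad z^0:=\zeta\mathbf 1.
$$
For $k=1,\dots,T$ do the following.

1. Take $\sigma_k:=\min\{S_{k-1}/(2\nu),\ \sqrt{\Lambda S_{k-1}/\nu}\}$, and form $S_k,\tau_k,b^k$.
2. Use Algorithm 2 to find $w^k\ge\zeta\mathbf 1$ with $\|w^k-\mathcal T_k(w^k)\|_1\le N^{-4}$.
3. Set $x^k:=b^k+\tau_kw^k$ and $z^k:=\mathcal T_k(w^k)$.

Here $K$ is the first index with $S_K\ge\Lambda/\varepsilon$, and $T$ is the first index with $S_T\ge2S_K$. For any sequence $(v^k)$ write
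$$
\operatorname{avg}v^k:=\frac1{S_T-S_K}\sum_{k=K+1}^T\sigma_kv^k.
$$
The output is $\hat x:=\operatorname{avg}x^k$.

### 2.3 A multiplicative method for the subproblem

Fix $k$ and drop it from the notation where possible. Split the gradient of (2.2) as $\nabla\Phi(z)=c(z)-g$, where
$$
\begin{aligned}
c(z)&:=\sigma\,[D(b)-D(b+\tau z)]+\log(z/\zeta)+\mathbf 1,\\
g&:=\sigma\,[D(b)-\mathbf 1]+\log(z^{k-1}/\zeta)+\mathbf 1.
\end{aligned} \tag{2.3}
$$
Since $D$ is nonincreasing, $c(z)\ge\mathbf 1$ whenever $z\ge\zeta\mathbf 1$.

**Algorithm 2 (inner loop).** Start from $z=\zeta\mathbf 1$. While $\|z-\mathcal T_k(z)\|_1>N^{-4}$, replace $z$ by
$$
z^+:=\max\{\zeta\mathbf 1,\ z\,g/c(z)\}. \tag{2.4}
$$

Each iteration, including the test, needs one evaluation of $D$. The update has the form of the image space reconstruction algorithm [8], and our potential function for it adapts that of Eggermont [14].

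The new observation is that *each subproblem makes the next one well conditioned*. It has three parts.

1. The sign structure of the Hessian implies that (2.4) converges linearly, with condition number of order $\max_jg_j$. Only an upper bound on $g$ matters.
2. The iterates $z^k$ stay in a box of logarithmic width $\Lambda$. The previous step therefore forces $D(x^{k-1})\le(1+\Lambda/\sigma_{k-1})\mathbf 1$.
3. By homogeneity, shrinking $x^{k-1}$ to $b^k$ multiplies $D$ by only $1+O(\nu\tau_k)$.

Hence $g\le O(\Lambda)\mathbf 1$ as long as $\nu\tau_k=O(1)$ and $\nu\sigma_k\tau_k=O(\Lambda)$. These conditions allow exactly the accelerated schedule of Algorithm 1. The argument uses nonnegativity throughout, which is why the lower bound of [12] does not apply.

### 2.4 Convergence results

Assumption 1 is in force in this subsection. We first state the guarantee for the inner loop.

**Proposition 1.** *Let $1\le k\le T$ and suppose that*
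$$
\zeta\mathbf 1\le z^{k-1}\le N^2\mathbf 1,\qquad \sigma_k[D(b^k)-\mathbf 1]\le5\Lambda\mathbf 1. \tag{2.5}
$$
*Then Algorithm 2 stops after $O(\Lambda^2)$ iterations.*

The next result shows that the outer loop maintains this hypothesis.

**Proposition 2.** *For every $1\le k\le T$, condition (2.5) holds, and*
$$
f(x^k)-f^*\le s\Lambda/S_k,\qquad \|z^k\|_1\le3s\Lambda.
$$

Together they give the general complexity bound.

**Theorem 1.** *Algorithm 1 uses $O\big(\Lambda^2(\sqrt{\nu/\varepsilon}+\nu\Lambda)\big)$ evaluations of $D$. Its output satisfies*
$$
D(\hat x)\le\operatorname{avg}D(x^k)\le(1+\varepsilon)\mathbf 1,\qquad 
\mathbf 1^\top\hat x\le\operatorname{avg}\langle x^k,D(x^k)\rangle+7s\varepsilon. \tag{2.6}
$$

These two inequalities are approximate dual feasibility and approximate complementary slackness. The first is obtained by telescoping and averaging, as in the analyses of the unaccelerated multiplicative method [5, 33]. Specializing to (1.2) gives our main result.

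**Theorem 2.** *Let $L\in\mathbb R^{n\times m}$ be nonnegative with no zero row, let $m\ge2$, and let $\varepsilon\in(0,1)$. Run Algorithm 1 with $h=-\ell$, $\nu=1$, $B=m$, $x^0=\mathbf 1/m$ and tolerance $\varepsilon/9$. Then $\bar x:=\hat x/\mathbf 1^\top\hat x$ satisfies*
$$
\eta(\bar x)\le\varepsilon\qquad\text{and}\qquad \ell^*-\ell(\bar x)\le\varepsilon.
$$
*The number of passes is*
$$
O\big(\varepsilon^{-1/2}\log^2(m/\varepsilon)+\log^3(m/\varepsilon)\big).
$$

The theorem and its proof are unchanged if the row weights $1/n$ are replaced by any positive weights summing to one.

The output also solves the dual problem studied in [32], which maximizes $\frac1n\sum_i\log u_i$ subject to $L^\top u\le n\mathbf 1$. Indeed, $u_i:=1/[(1+\varepsilon)(L\bar x)_i]$ is feasible and has duality gap $\log(1+\varepsilon)$. This dual is the proportional fairness problem of [7].

### 2.5 Comparison of the computational cost with other first order methods

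Table 1 lists worst-case guarantees. Our method accesses $L$ only through products and stores $O(n+m)$ further numbers. Any sparsity or fast multiplication routine for $L$ therefore carries over to it.

| Method | Passes for accuracy $\varepsilon$ |
|---|---|
| Frank–Wolfe [34] | $\tilde O(n/\varepsilon)$ |
| Bregman gradient [3, 22] | $\tilde O(m/\varepsilon)$ |
| Accelerated method for the dual [7] | $\tilde O(1/\varepsilon)$ |
| EM [21, 33] | $O(\varepsilon^{-1}\log m)$ |
| Algorithm 1 | $\tilde O(\varepsilon^{-1/2})$ |

*Table 1: Bounds that hold for every nonnegative $L$.*

The exponent for EM is not an artifact of its analysis. Take $n=1$ and $L=(1,\,1-1/t)$ with $t\ge2$, and start from uniform weights. During the first $t$ steps $x_2/x_1\ge(1-1/t)^t\ge1/4$, so the error remains at least $1/(5t)$.

## 3 A matching lower bound

Call an algorithm *symmetric* if it starts from the all-ones vectors in $\mathbb R^m$ and $\mathbb R^n$ and creates new vectors in only two ways:

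- by multiplying a stored vector by $L$ or $L^\top$;
- by forming $(\varphi(v^1_j,\dots,v^r_j))_j$ from stored vectors $v^1,\dots,v^r$ of equal length.

The function $\varphi$ is arbitrary and may be chosen adaptively. Inner products, line searches and projections onto the simplex are therefore free.

The class contains Algorithm 1. From the uniform starting point, it also contains EM, projected and mirror gradient methods with or without momentum, and Newton methods whose linear systems are solved by conjugate gradients. It does not contain matrix factorizations or sequential coordinate updates.

**Theorem 3.** *For every $t\ge1$ there is a $0$–$1$ matrix $L$ with $m\le t+3$ columns and $m+1$ rows such that the following holds. Every $x\in\Delta_m$ produced by a symmetric algorithm with at most $t$ products satisfies*
$$
\ell^*-\ell(x)\ge\frac1{8(t+4)^2}.
$$

The instance has $m=O(\varepsilon^{-1/2})$ at accuracy $\varepsilon$. So Theorem 2 is optimal in this class up to a factor $O(\log^2(1/\varepsilon))$. The proof is a locality argument on a path, of the kind used in distributed optimization [20].

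## 4 Applications beyond mixture models

### 4.1 D-optimal design

Let $v_1,\dots,v_m$ span $\mathbb R^d$. Put $M(x):=\sum_jx_jv_jv_j^\top$ and $h(x):=-d^{-1}\log\det M(x)$. Then
$$
D_j(x)=d^{-1}v_j^\top M(x)^{-1}v_j,\qquad \partial_j\partial_lh(x)=d^{-1}\big(v_j^\top M(x)^{-1}v_l\big)^2.
$$
Each $D_j$ is nonnegative, convex and homogeneous of degree $-1$, and $\langle x,D(x)\rangle=1$. The Hessian has nonnegative entries. The proof of Theorem 2 uses no other properties.

Hence, with the number of gradient evaluations given in Theorem 2, we obtain a design $\bar x$ with
$$
\max_jv_j^\top M(\bar x)^{-1}v_j\le(1+\varepsilon)d.
$$
This is also the criterion for an approximate John ellipsoid. The multiplicative algorithm of [5] needs $O(\varepsilon^{-1}\log(m/d))$ evaluations to meet it.

### 4.2 Packing and covering linear programs

For a nonnegative matrix $L$ with no zero row, consider
$$
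\mathrm{OPT}:=\min\{\mathbf 1^\top x:\ Lx\ge\mathbf 1,\ x\ge0\}=\max\{\mathbf 1^\top u:\ L^\top u\le\mathbf 1,\ u\ge0\}. \tag{4.1}
$$
Every packing or covering program can be scaled to this form. An algorithm is called *width-independent* if its iteration count is at most polylogarithmic in the dimensions and in the range of the entries.

Luby and Nisan [23] gave such a parallel algorithm with $\tilde O(\varepsilon^{-4})$ rounds. This was improved to $\tilde O(\varepsilon^{-3})$ in [1] and to $\tilde O(\varepsilon^{-2})$ in [24]. The dependence $1/\varepsilon$ has been reached by sequential randomized coordinate methods [2, 29], and by parallel methods that pay for the width [4]. Randomized coordinate methods also accelerate nonnegative least squares with nonnegative data [10].

Applying Theorem 1 to a power smoothing of (4.1), as used in fair allocation [13], gives the dependence $1/\varepsilon$ with neither restriction.

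**Theorem 4.** *For $\varepsilon\in(0,1)$, a deterministic algorithm finds feasible points $x$ and $u$ of (4.1) with $\mathbf 1^\top x\le(1+\varepsilon)\mathbf 1^\top u$ in*
$$
O\big(\varepsilon^{-1}\log^4(2mn/\varepsilon)\big)
$$
*rounds. Each round consists of a product with $L$, a product with $L^\top$, coordinatewise operations and a sum.*

*Conversely, on the matrix of Theorem 3, every feasible $x$ produced by a symmetric algorithm with at most $t$ products has $\mathbf 1^\top x\ge\big(1+\frac1{2(t+4)}\big)\mathrm{OPT}$.*

## 5 Conclusion

The discretized NPMLE can be computed and certified in $\tilde O(\varepsilon^{-1/2})$ passes, whatever the kernel, the dimension and the sample size. This rate cannot be improved by symmetric matrix–vector methods. The acceleration comes from an implicit step whose optimality condition keeps the following step well conditioned.

Our results are worst-case complexity bounds. We have not tuned the constants or run experiments, and we make no claim about running times relative to the solver of [32]. The lower bound covers only symmetric algorithms. Natural next questions are whether warm starts remove the factor $\Lambda^2$, and whether the method extends to mixed packing–covering programs.

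## Appendix A: Proofs of the main results

We first record some facts about the parameters. Since $N\ge100$, we have $23\le\Lambda\le N/4$ and $m\zeta\le N^{-2}/100$. The step size rule gives $S_k\le\frac32S_{k-1}$. Consequently
$$
\sigma_1=\frac1{2B\nu}\ge\frac{50}N,\qquad \sigma_{k-1}\le\sigma_k\le\tfrac32\sigma_{k-1},\qquad S_T\le3S_K\le\frac{9\Lambda}{2\varepsilon}\le\frac{N^2}{80}. \tag{A.1}
$$

### A.1 Proof of Proposition 1

Put $G:=7\Lambda$. Since $\log(N^2/\zeta)=\Lambda$, (2.3) and (2.5) give $g\le G\mathbf 1$.

The function $\Phi$ is strictly convex and coercive on $\{z\ge\zeta\mathbf 1\}$, so it has a unique minimizer $z^*$, and $z^*=\mathcal T_k(z^*)$. If $z_j^*>\zeta$, then $c_j(z^*)=g_j$, and hence $\log(z_j^*/\zeta)\le G$. As $e^G=N^{35}$, we get $\|z^*\|_1\le N^{33}$.

**Step 1: a separable majorization.** The matrix
$$
W(z):=\nabla^2\Phi(z)=\sigma\tau\,\nabla^2h(b+\tau z)+\mathrm{Diag}(1/z)
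$$
has nonnegative entries. Convexity of each $D_j$ gives
$$
D(b)-D(b+\tau z)\ge\tau\,\nabla^2h(b+\tau z)\,z.
$$
Therefore $W(z)z\le c(z)$ for $z\ge\zeta\mathbf 1$. Using $2\delta_j\delta_l\le\delta_j^2z_l/z_j+\delta_l^2z_j/z_l$, we obtain for every $\delta\in\mathbb R^m$
$$
\delta^\top W(z)\delta\le\sum_j\frac{(W(z)z)_j}{z_j}\,\delta_j^2\le\sum_j\frac{c_j(z)}{z_j}\,\delta_j^2. \tag{A.2}
$$

Let $\Omega(z):=\Phi(z)+\langle g,z\rangle$, so that $\nabla\Omega=c$. The Hessian of $v\mapsto\Omega(\sqrt v)$ at $v=z^2$ is
$$
\tfrac14\,\mathrm{Diag}(1/z)\,\big[W(z)-\mathrm{Diag}(c(z)/z)\big]\,\mathrm{Diag}(1/z).
$$
By (A.2) this function is concave on $[\zeta^2,\infty)^m$, so it lies below its tangent plane. In terms of $\Phi$, this says that for all $z,z'\ge\zeta\mathbf 1$,
$$
\Phi(z')\le\Phi(z)+\langle\nabla\Phi(z),z'-z\rangle+\frac12\sum_j\frac{c_j(z)}{z_j}(z_j'-z_j)^2.
$$

The point $z^+$ in (2.4) minimizes the right side over $z'\ge\zeta\mathbf 1$. Its optimality condition, tested at $z'=z$, gives
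$$
\sum_j\frac{c_j(z)}{z_j}(z_j^+-z_j)^2\le\langle\nabla\Phi(z),z-z^+\rangle.
$$
Combining the last two displays yields
$$
\langle\nabla\Phi(z),z-z^+\rangle\le2\,[\Phi(z)-\Phi(z^+)]. \tag{A.3}
$$

**Step 2: a weighted divergence.** Define $V(z):=\sum_j\max\{g_j,0\}\,\mathrm{kl}(z_j^*,z_j)$. We claim that
$$
\langle\nabla\Phi(z),z^+-z^*\rangle\le V(z)-V(z^+). \tag{A.4}
$$
We check this coordinate by coordinate. The $j$-th term on the left is $(g_j-c_j)(z_j^*-z_j^+)$, where $c_j=c_j(z)$.

If $g_j\le0$, then $\partial_j\Phi>0$ throughout the feasible set. Thus $z_j^*=z_j^+=\zeta$, and both sides vanish.

If $g_j>0$, put $r:=z_j^+/z_j$. From $\log r\ge1-1/r$ we get
$$
g_j\big[\mathrm{kl}(z_j^*,z_j)-\mathrm{kl}(z_j^*,z_j^+)\big]=g_j\big[z_j^*\log r+z_j-z_j^+\big]\ge(g_j-g_j/r)(z_j^*-z_j^+).
$$
There are two cases. Either $r=g_j/c_j$, and the right side equals $(g_j-c_j)(z_j^*-z_j^+)$. Or $z_j^+=\zeta\le z_j^*$ and $r\ge g_j/c_j$, and the right side is at least that quantity. This proves (A.4).

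**Step 3: linear convergence.** Since $\Phi-\mathrm{KL}(\cdot,z^{k-1})$ is convex, we have
$$
\langle\nabla\Phi(z),z-z^*\rangle\ge\Phi(z)-\Phi(z^*)+\mathrm{KL}(z^*,z),\qquad \Phi(z)-\Phi(z^*)\ge\mathrm{KL}(z,z^*). \tag{A.5}
$$
The second inequality also uses the optimality of $z^*$.

Let $E(z):=V(z)+2[\Phi(z)-\Phi(z^*)]$. Add (A.3) and (A.4), and use (A.5) together with $\mathrm{KL}(z^*,z)\ge V(z)/G$. This gives
$$
E(z)-E(z^+)\ge\Phi(z)-\Phi(z^*)+V(z)/G\ge E(z)/G.
$$
At the starting point $z=\zeta\mathbf 1$ we have $V(z)\le G^2\|z^*\|_1$ and
$$
\Phi(z)-\Phi(z^*)\le\langle g-c(z),z^*-z\rangle\le G\|z^*\|_1.
$$
After $t$ iterations, therefore, $\mathrm{KL}(z,z^*)\le G^2N^{33}e^{-t/G}$.

**Step 4: the stopping test.** We have $\mathrm{kl}(z_j,z_j^*)\ge\zeta\big(\sqrt{z_j/z_j^*}-1\big)^2$. So after $O(\Lambda^2)$ iterations,
$$
\theta:=\|\log(z/z^*)\|_\infty\le N^{-41}.
$$
The vectors $b+\tau z$ and $b+\tau z^*$ then agree coordinatewise up to a factor $e^{\pm\theta}$. By monotonicity and homogeneity, their values of $D$ agree up to a factor $e^{\pm\nu\theta}$.

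Both values are at most $D(b)$, and $\sigma D(b)\le(\sigma+5\Lambda)\mathbf 1\le N^2\mathbf 1$ by (2.5) and (A.1). Since $z^*=\mathcal T_k(z^*)$, it follows that
$$
\|\log(\mathcal T_k(z)/z^*)\|_\infty\le2\nu N^2\theta\le N^3\theta.
$$
Hence $\|z-\mathcal T_k(z)\|_1\le2(1+N^3)\theta\|z^*\|_1\le N^{-4}$, and the algorithm stops. $\square$

### A.2 Proof of Proposition 2

Write $\delta_k:=f(x^k)-f^*\ge0$. By Assumption 1(d), there is $x^\circ>0$ with $\mathbf 1^\top x^\circ\le s$ and $f(x^\circ)\le f^*+m\zeta$. Put $u^\circ:=x^\circ+\zeta\mathbf 1$. Since $h$ is nonincreasing,
$$
f(u^\circ)\le f^*+2m\zeta,\qquad \|u^\circ\|_1\le1.01\,s\le N.
$$
In particular, $\mathrm{KL}(u^\circ,z^0)\le\|u^\circ\|_1\log(N/\zeta)\le0.81\,s\Lambda$.

We argue by induction on $k$, carrying along the additional claim
$$
\sigma_k[D(x^k)-\mathbf 1]\le\log(z^k/z^{k-1})\le\Lambda\mathbf 1. \tag{A.6}
$$

**Step 1: condition (2.5).** The bounds on $z^{k-1}$ hold by definition for $k=1$. For $k\ge2$ they follow from the induction hypothesis, because $3s\Lambda\le N^2$.

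By homogeneity, $D(b^k)=\rho_kD(x^{k-1})$ with $\rho_k:=(1+\sigma_k/S_{k-1})^\nu$. Since $\nu\sigma_k/S_{k-1}\le1/2$,
$$
\rho_k\le1+2\nu\sigma_k/S_{k-1}\le2,\qquad \sigma_k(\rho_k-1)\le2\nu\sigma_k^2/S_{k-1}\le2\Lambda.
$$
For $k=1$ we get $\sigma_1D(b^1)\le2\sigma_1B\,\mathbf 1\le\mathbf 1$. For $k\ge2$, (A.1) and (A.6) at index $k-1$ give
$$
\sigma_k[D(b^k)-\mathbf 1]=\sigma_k(\rho_k-1)\mathbf 1+\rho_k\sigma_k[D(x^{k-1})-\mathbf 1]\le(2\Lambda+3\Lambda)\mathbf 1.
$$
Thus (2.5) holds, and Proposition 1 shows that $w^k$, $x^k$ and $z^k$ are well defined. Moreover,
$$
0\le D(x^k)\le D(b^k)\le(1+5\Lambda/\sigma_1)\mathbf 1,
$$
so $\|\nabla f(x^k)\|_\infty\le N^2$.

**Step 2: the basic inequality.** The point $z^k$ minimizes $\sigma_k\langle\nabla f(x^k),z\rangle+\mathrm{KL}(z,z^{k-1})$ over $z\ge\zeta\mathbf 1$. For every $u\ge\zeta\mathbf 1$, its optimality condition gives
$$
\sigma_k\langle\nabla f(x^k),z^k-u\rangle\le\langle\log(z^k/z^{k-1}),u-z^k\rangle\le\mathrm{KL}(u,z^{k-1})-\mathrm{KL}(u,z^k).
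$$
The stopping test gives $\langle\nabla f(x^k),w^k-z^k\rangle\le N^{-2}$. Finally, $\sigma_k(x^k-w^k)=S_{k-1}(x^{k-1}-x^k)$, so convexity gives
$$
\sigma_k\langle\nabla f(x^k),x^k-w^k\rangle\le S_{k-1}(\delta_{k-1}-\delta_k).
$$
Adding the three bounds, we obtain for every $u\ge\zeta\mathbf 1$
$$
\sigma_k\langle\nabla f(x^k),x^k-u\rangle\le S_{k-1}(\delta_{k-1}-\delta_k)+\mathrm{KL}(u,z^{k-1})-\mathrm{KL}(u,z^k)+\sigma_kN^{-2}. \tag{A.7}
$$

**Step 3: closing the induction.** Take $u=u^\circ$ in (A.7). The left side is at least $\sigma_k(\delta_k-2m\zeta)$. Summing over steps $1,\dots,k$ gives
$$
S_k\delta_k+\mathrm{KL}(u^\circ,z^k)\le S_0\delta_0+\mathrm{KL}(u^\circ,z^0)+2S_TN^{-2}\le1+0.81\,s\Lambda+\tfrac1{40}\le s\Lambda.
$$
This proves the bound on $\delta_k$. Next, $\mathrm{kl}(a,b)\ge b/2-a\log2$, because the difference equals $\mathrm{kl}(a,b/2)$. Hence
$$
\|z^k\|_1\le2s\Lambda+2\|u^\circ\|_1\le3s\Lambda\le N^2.
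$$
The first inequality in (A.6) follows from the definition of $z^k$. The second follows from $z^k\le N^2\mathbf 1$ and $z^{k-1}\ge\zeta\mathbf 1$. $\square$

### A.3 Proof of Theorem 1

**Cost.** While $S_{k-1}\le4\nu\Lambda$, we have $S_k=(1+\frac1{2\nu})S_{k-1}$. This phase lasts $O(\nu\log(4\nu\Lambda B))=O(\nu\Lambda)$ steps. Afterwards,
$$
\sqrt{S_k}-\sqrt{S_{k-1}}=\frac{\sigma_k}{\sqrt{S_k}+\sqrt{S_{k-1}}}\ge\frac13\sqrt{\Lambda/\nu}.
$$
By (A.1), there are $O(\sqrt{\nu/\varepsilon})$ further steps. By Propositions 1 and 2, each step uses $O(\Lambda^2)$ evaluations of $D$.

**Dual feasibility.** Let $\bar S:=S_T-S_K$, so that $\Lambda/\varepsilon\le S_K\le\bar S\le2S_K$. Summing the first inequality of (A.6) over $K<k\le T$ gives
$$
\bar S\,\big[\operatorname{avg}D(x^k)-\mathbf 1\big]\le\log(z^T/z^K)\le\Lambda\mathbf 1.
$$
Also $D(\hat x)\le\operatorname{avg}D(x^k)$ by Assumption 1(b). This proves the first part of (2.6).

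**Complementary slackness.** Sum (A.7) over $K<k\le T$ with $u=\zeta\mathbf 1$. We have $\langle\nabla f(x^k),\zeta\mathbf 1\rangle\le m\zeta$ and $\mathrm{KL}(\zeta\mathbf 1,z^K)\le\|z^K\|_1\le3s\Lambda$. By Proposition 2,
$$
\sum_{k=K+1}^TS_{k-1}(\delta_{k-1}-\delta_k)=S_K\delta_K-S_T\delta_T+\sum_{k=K+1}^T\sigma_k\delta_k\le s\Lambda+\frac{\bar S}{S_K}\,s\Lambda\le3s\Lambda.
$$
Therefore
$$
\bar S\operatorname{avg}\langle\mathbf 1-D(x^k),x^k\rangle\le6s\Lambda+S_T(m\zeta+N^{-2})\le7s\Lambda.
$$
Dividing by $\bar S\ge\Lambda/\varepsilon$ gives the second part of (2.6). $\square$

### A.4 Proof of Theorem 2

For $h=-\ell$, the map $D$ is given by (1.3). Each $D_j$ is nonnegative, convex and homogeneous of degree $-1$. The Hessian entries $\frac1n\sum_iL_{ij}L_{il}/(Lx)_i^2$ are nonnegative. So (a)–(c) of Assumption 1 hold with $\nu=1$. Also $\langle x,D(x)\rangle=1$ for every $x>0$.

Since $h(cx)=h(x)-\log c$, normalizing $x$ never increases $f$. We may thus take $s=1$. The identity $\langle x^0,D(x^0)\rangle=1$ gives $D(x^0)\le m\mathbf 1$. Every $x\in\Delta_m$ satisfies $x\le mx^0$, so $f(x^0)-f^*\le\log m$. Hence (d) holds with $B=m$.

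Theorem 1 with tolerance $\varepsilon/9$ now gives
$$
D(\bar x)=(\mathbf 1^\top\hat x)\,D(\hat x)\le(1+7\varepsilon/9)(1+\varepsilon/9)\mathbf 1\le(1+\varepsilon)\mathbf 1.
$$
The bound on $\ell^*-\ell(\bar x)$ follows from Jensen's inequality. The bound on the number of passes follows from $\Lambda=O(\log(m/\varepsilon))$. $\square$

### A.5 Proof of Theorem 3

Let $m\in\{t+2,t+3\}$ be odd and $n=m+1$. Index the rows by $0,\dots,m$ and define
$$
(Lx)_i:=x_i+x_{i+1},\qquad\text{with the convention } x_0=x_{m+1}=0.
$$
The row–column incidence graph is a path. Row $i$ is at position $2i$ and column $j$ is at position $2j-1$.

We claim that after $r$ products, each stored vector is constant on those of its coordinates at distance at least $r$ from both ends of the path. This holds for $r=0$, and coordinatewise operations preserve it. A vertex at distance at least $r+1$ from both ends has exactly two neighbors, each at distance at least $r$. So a product preserves the claim with $r$ replaced by $r+1$.

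The columns $j=(m+1)/2$ and $j+1$ are at distance at least $m-2\ge t$ from both ends. Hence the output satisfies $x_j=x_{j+1}$.

For $x\in\Delta_m$, the vector $q:=Lx/2$ is a probability vector, and
$$
\ell(x)=\log(2/n)-\mathrm{KL}(\mathbf 1/n,q).
$$
Let $x^*$ equal $2/n$ on odd coordinates and $0$ on even ones. Then $x^*\in\Delta_m$ and $Lx^*/2=\mathbf 1/n$, so $x^*$ is optimal.

Put $e:=x-x^*$. The recursion $e_0=0$, $e_i+e_{i+1}=(Le)_i$ gives $\|e\|_\infty\le\|Le\|_1$. Since $x_j=x_{j+1}$,
$$
\frac2n=|e_j-e_{j+1}|\le2\|Le\|_1=4\|q-\mathbf 1/n\|_1.
$$
Pinsker's inequality now gives $\ell^*-\ell(x)\ge1/(8n^2)$, and $n\le t+4$. $\square$

### A.6 Proof of Theorem 4

**Upper bound.** It suffices to achieve the ratio $1+O(\varepsilon)$ for $\varepsilon\le1/100$. Multiply $L$ by a scalar so that $\min_i\max_jL_{ij}=1$. Then $1\le\mathrm{OPT}\le n$. Set
$$
r:=\frac3\varepsilon\log\frac{2n}\varepsilon,\qquad \nu:=r+1,\qquad h(x):=\frac1r\sum_i(Lx)_i^{-r}.
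$$
Then $D(x)=L^\top(Lx)^{-\nu}$, and (a)–(c) of Assumption 1 hold.

For (d), take $x^0=\mathbf 1$ and $B=2(m+n)$. Since $(Lx^0)_i\ge\max_jL_{ij}\ge1$, we have $D(x^0)\le n\mathbf 1$ and $f(x^0)\le m+n$, while $f^*\ge0$. Evaluating $f$ near $\frac32$ times an optimal cover gives
$$
f^*\le\tfrac32\mathrm{OPT}+n(2/3)^r<2\,\mathrm{OPT}.
$$
Because $f(x)\ge\mathbf 1^\top x$, we may take $s=2\,\mathrm{OPT}$.

Run Algorithm 1. By Theorem 1 it uses $O(\varepsilon^{-1}\log^4(2mn/\varepsilon))$ evaluations of $D$. Define
$$
\hat u:=\operatorname{avg}\,(Lx^k)^{-\nu},\qquad u:=\hat u/(1+\varepsilon),\qquad x:=(1+\varepsilon)\hat x.
$$
By (2.6), $L^\top\hat u=\operatorname{avg}D(x^k)\le(1+\varepsilon)\mathbf 1$, so $u$ is feasible. Every row of $L$ has an entry at least $1$, so $D(\hat x)\le(1+\varepsilon)\mathbf 1$ implies $(L\hat x)_i^{-\nu}\le1+\varepsilon$ for all $i$. Hence $x$ is feasible.

For every $y>0$, considering the cases $y\le1+\varepsilon$ and $y>1+\varepsilon$ shows that
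$$
y^{-r}\le(1+\varepsilon)y^{-\nu}+(1+\varepsilon)^{-r}.
$$
By the choice of $r$, we have $n(1+\varepsilon)^{-r}\le\varepsilon$. Since $\langle x^k,D(x^k)\rangle=\sum_i(Lx^k)_i^{-r}$, the second part of (2.6) gives
$$
\mathbf 1^\top\hat x\le(1+\varepsilon)\mathbf 1^\top\hat u+\varepsilon+14\varepsilon\,\mathrm{OPT}.
$$
Using $1\le\mathrm{OPT}\le\mathbf 1^\top x$, we conclude that $\mathbf 1^\top x\le(1+O(\varepsilon))\mathbf 1^\top u$.

**Lower bound.** Take the matrix of Section A.5, and let $x^*$ be the indicator of the odd coordinates. Then $Lx^*=\mathbf 1$. Since every column of $L$ sums to $2$, we have $\mathrm{OPT}=n/2$.

For a feasible $x$ and $e:=x-x^*$, we have $Le\ge0$, and so $\|Le\|_1=2(\mathbf 1^\top x-n/2)$. As in Section A.5, the output of a symmetric algorithm has $x_j=x_{j+1}$, which forces $1\le2\|Le\|_1$. Therefore
$$
\mathbf 1^\top x\ge\frac n2+\frac14=\Big(1+\frac1{2n}\Big)\mathrm{OPT},
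$$
and $n\le t+4$. $\square$
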